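\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{\sc Theorem}
\newtheorem{prop}{\sc Proposition}
\newcommand{\Z}{{\bf Z}}\newcommand{\Q}{{\bf Q}}\newcommand{\R}{{\bf R}}\newcommand{\F}{{\bf F}}
\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}\newcommand{\cU}{\mathcal U}\newcommand{\cS}{\mathcal S}
\newcommand{\zm}{\zeta^{\mathfrak m}}\newcommand{\tr}{{\rm tr}}\newcommand{\pol}{{\rm pol}}
\newcommand{\Nm}{{\rm N}}\newcommand{\Fr}{{\rm Fr}}
\title{RELATIONS AMONG MULTIPLE ZETA VALUES\\ IN POLYNOMIAL TIME}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a probabilistic algorithm which finds all the motivic linear relations among any given multiple zeta values, or products of them, in time polynomial in their number and their weight. It uses Akhilesh's double tails to evaluate one random conjugate of these numbers under the motivic Galois group. Its correctness rests on an a priori bound for denominators, of the kind expected by Brown. No conjecture is assumed.
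\end{abstract}

\section{Introduction}

The letter $C$ denotes an absolute constant, which may change from one formula to the next. We identify binary words with monomials in two non-commuting variables, by $0\mapsto x$ and $1\mapsto y$. The multiple zeta value $\zeta(w)$ of an admissible word is normalized as in \cite{Ak}, so that $\zeta(x^{n-1}y)=\zeta(n)$. For other words we use the shuffle regularization with $\zeta(x)=\zeta(y)=0$. The series $\Phi=\sum_w\zeta(w)w$ is {\it the Drinfeld associator}, up to the sign of $y$.

Let $\cH=\bigoplus\cH_k$ be the $\Q$-algebra of {\it motivic multiple zeta values} $\zm(w)$, graded by the weight \cite{Br1}. Let $\cH_{k,\Z}$ be the $\Z$-span of the $\zm(w)$ of weight $k$. A product $\zm(w_1)\cdots\zm(w_l)$ of total weight $k$ will be called a {\it monomial of weight $k$}. It lies in $\cH_{k,\Z}$, by the shuffle product.

Every relation in $\cH$ holds for the real numbers $\zeta(w)$, and the period conjecture predicts the converse. The recent proofs of the Deligne--Drinfeld conjecture, first in the OpenAI Math Release and then by Hirose (see \cite{Hi}), show that the relations in $\cH$ are exactly the consequences of the associator relations.

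The recurrences for double tails found in \cite{Ak} give $D$ digits of a value of weight $k$ in time polynomial in $k$ and $D$. Such digits serve above all to discover relations. But no number of digits is known to suffice to prove one. On the other hand, the exact methods take time exponential in $k$, even for a single short identity. This is the case for linear algebra on double shuffle relations \cite{BBV}, for Brown's decomposition algorithm \cite{Br2}, and for Hirose's reduction to the Hoffman basis \cite{Hi}. They work in spaces of dimension at least $\dim\cH_k$, which grows like $1.3247^k$.

Our purpose is to show that relations can be found, at the motivic level, at a cost which is polynomial like that of computing digits:

\begin{thm}\label{T1}--- There is a probabilistic algorithm which, given monomials $\xi_1,\ldots,\xi_s$ of weight $k$ and an integer $e\geqslant1$, runs in time polynomial in $s$, $k$ and $e$, and returns with probability at least $1-2^{-e}$ a basis of the lattice
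$$\{u\in\Z^s:\ u_1\xi_1+\ldots+u_s\xi_s=0\}.$$
\end{thm}

In particular, any polynomial identity between motivic multiple zeta values, written as a sum of monomials, can be decided in probabilistic polynomial time. This settles efficiently, for these periods, the motivic form of the equality problem of Kontsevich and Zagier \cite{KZ}. Theorem \ref{T1} is proved in Section \ref{S7}.

Brown's algorithm has to recognize rational numbers from their decimal expansions, and he expressed in \cite[\S1]{Br2} the expectation that their denominators admit a small a priori bound. We prove the following one in Section \ref{S5}:

\begin{thm}\label{T2}--- For each $n\geqslant2$ there is a linear form $\varphi_n:\cH_n\to\Q$, with integer values on $\cH_{n,\Z}$, such that $N_n=\varphi_n(\zm(n))$ satisfies
$$1\leqslant N_n\leqslant\exp(Cn^3).$$
When $n$ is odd, it can be chosen to vanish on $\zm(2)\cH_{n-2}$. In particular, if $c\in\Q$ and $c\,\zm(n)\in\cH_{n,\Z}$, then $N_nc\in\Z$.
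\end{thm}

In Section \ref{S2} we attach to each $\xi\in\cH_k$ a real polynomial $P_\xi(t_1,\ldots,t_k)$, linear in $\xi$. Its value at $0$ is the period of $\xi$, and its other values are conjugates of that period under the motivic Galois group. Double tails allow us to compute them quickly. The period of a non-zero element of $\cH_{k,\Z}$ may be arbitrarily small. We show in Section \ref{S6} that its conjugates are not:

\begin{thm}\label{T3}--- Let $\xi$ be a non-zero element of $\cH_{k,\Z}$, and let $t$ be drawn uniformly from $\{1,\ldots,L\}^k$. With probability at least $1-k^2/L$, we have
$$|P_\xi(t)|\geqslant\exp(-Ck^3)\,L^{-k^2}.$$
\end{thm}

Thus $O(k^3)$ decimal places of one random conjugate decide whether $\xi=0$, whatever the coefficients of $\xi$. For example, when $\xi=a\,\zm(3)^2-b\,\zm(6)$, one has $P_\xi(t)=a\,\zeta(3)^2(1+2\sum t_i^3)^2-b\,\zeta(6)$.

For odd $n$, our proof of Theorem \ref{T2} needs the following auxiliary estimate. Vandiver's conjecture predicts that its left hand side is $1$. The published bounds known to us \cite{So} are doubly exponential, which is not enough, so we give a proof in Sections \ref{S3} and \ref{S4}.

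\begin{thm}\label{T4}--- For odd $n\geqslant3$, we have $\prod_{p\neq2}|H^2(\Z[1/p],\Z_p(n))|\leqslant\exp(Cn^3)$.
\end{thm}

Several ideas are borrowed. Descent along the coaction is that of \cite{Br2}, and the series $W$ of Section \ref{S2} is Brown's \cite{Br3}. Testing non-commutative polynomials on matrices is a standard device \cite{BW}. The Galois action was used to bound denominators of associators in \cite{APS}. The symbol of Section \ref{S3} is a variant, with polynomial coefficients, of the Eisenstein cocycles of Sharifi--Venkatesh \cite{SV} and Lecouturier--Sharifi--Shih--Wang \cite{LSSW}. Section \ref{S4} uses the cup product calculus of \cite{MS} and the method of auxiliary primes of \cite{MR}.

\section{Computing conjugates by double tails}\label{S2}

We recall the following facts from \cite{DG} and \cite[\S\S2--3]{Br1}. Put $\cA=\cH/\zm(2)\cH$.

$a)$ Let $\cX$ be the set of series $F=\sum F_ww\in\R\langle\!\langle x,y\rangle\!\rangle$ for which $\zm(w)\mapsto F_w$ defines an algebra homomorphism $\cH\to\R$. We write it $\xi\mapsto\langle\xi,F\rangle$. The set $\cX$ contains $\Phi$ and is stable under $F\mapsto F_t=F(tx,ty)$. The subset $\cU$ defined by $F_{xy}=0$ is a group, which acts on $\cX$ by
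\begin{equation}\label{E1}
g\circ F=g\cdot F(x,g^{-1}yg).
\end{equation}
It acts simply transitively on each fibre of $F\mapsto F_{xy}$.

$b)$ This action is dual to a coaction $\Delta:\cH\to\cA\otimes\cH$. For a linear form $\varphi$ on $\cA_j$, put $\partial_\varphi=(\varphi\otimes1)\Delta$. Since (\ref{E1}) has integer coefficients, $\partial_\varphi$ maps $\cH_{k,\Z}$ into $\cH_{k-j,\Z}$ when $\varphi$ is integral on the words of length $j$.

$c)$ The graded dual of $\cA$ is generated as an algebra by elements $\sigma_3,\sigma_5,\ldots$, and acts on $\cH$ through $\varphi\mapsto\partial_\varphi$. For odd $j\geqslant3$, a form $\varphi$ on $\cA_j$ is equal to $\varphi(\zm(j))\sigma_j$ plus a combination of products of at least two generators. The common kernel of the $\partial_{\sigma_j}$ is $\Q[\zm(2)]$.

\medskip
By $a)$, there is a unique $W\in\cU$ such that $W\circ\Phi_{-1}=\Phi$, that is,
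\begin{equation}\label{E2}
W=\Phi\cdot\Phi(-x,-W^{-1}yW)^{-1}.
\end{equation}
The coefficient of $x^{j-1}y$ is additive under (\ref{E1}). Hence $\langle\zm(j),W\rangle=2\zeta(j)$ for odd $j\geqslant3$. For $\xi\in\cH_k$ we define
\begin{equation}\label{E3}
\Psi(t)=W_{t_1}\circ\ldots\circ W_{t_k}\circ\Phi,\qquad P_\xi(t)=\langle\xi,\Psi(t)\rangle.
\end{equation}
This is a polynomial of degree at most $k$ in $t$.

\begin{prop}\label{P1}--- Let $\xi$ be a monomial of weight $k$. The coefficients of $P_\xi$ are at most $\exp(Ck^2)$ in absolute value. Given $t\in\{1,\ldots,L\}^k$ and an integer $D\geqslant2$, one can compute an integer within $1$ of $D\,P_\xi(t)$ in time polynomial in $k$, $\log L$ and $\log D$.
\end{prop}

Let $\Phi^0$ be the part of $\Phi$ supported on admissible words. Written as a generating series, Theorem 6 of \cite{Ak} states that
\begin{equation}\label{E4}
\Phi^0=1+\sum_{m\geqslant1}\binom{2m}{m}^{-1}U_m\,x\,(m-y)^{-1}\,\frac{3m-x-y}{m}\,(m-x)^{-1}\,y\,V_m,
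\end{equation}
where $U_1=V_1=1$, $U_{m+1}=U_m(1+x(m-y)^{-1})$ and $V_{m+1}=(1+(m-x)^{-1}y)V_m$. Stopping the sum at $m=N$ changes a coefficient of weight $j$ by at most $6jN4^{-N}$ (last section of \cite{Ak}).

One recovers $\Phi$ by the formula of Le and Murakami \cite[Appendix]{LM}. If $\alpha$ and $\beta$ are central variables and $\Phi^0(x-\alpha,y-\beta)=\sum G_{a,b}\,\beta^a\alpha^b$, then $\Phi=\sum y^aG_{a,b}\,x^b$. A coefficient of weight $j$ of $\Phi$ is thus a signed sum of at most $3^j$ coefficients of $\Phi^0$, and these lie in $[0,2]$. Let $\Phi^{[N]}$ be the series obtained in the same way from the truncated sum. Its coefficients of weight $j$ lie in $d^{-j}\Z$, where $d=((2N)!)^2$.

Starting from $1$, each iteration of (\ref{E2}) gives one more degree of $W$. So, up to degree $k$, the series $\Psi(t)$ is built from $\Phi$ by $O(k)$ nested products, inversions, rescalings and substitutions $y\mapsto g^{-1}yg$.

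Perform these operations on a series with constant term $1$ and indeterminate coefficients $F_w$, giving $F_w$ the weight $|w|$. At each stage, the coefficient of a word of length $j$ is an integer polynomial in $t$ and the $F_w$, homogeneous of weight $j$ in the latter. Say that a series has {\it size} at most $\varrho$ if the sum of the absolute values of the coefficients of this polynomial is at most $\varrho^j$, for every word of every length $j$. In a product, an inverse, or a substitution (with $g^{-1}$ already formed), a word of length $j$ receives at most $3^j$ terms. So each operation multiplies the largest size by at most $3$, and $\Psi$ has size at most $C^k$.

This proves the first assertion. It also shows that replacing $\Phi$ by $\Phi^{[N]}$ changes $P_\xi(t)$ by at most $\exp(Ck^2)L^kN4^{-N}$. We may therefore take $N=O(k^2+k\log L+\log D)$.

It remains to compute the approximate value, which we do for each factor $\zm(\varepsilon_1\ldots\varepsilon_j)$ of $\xi$. Let $A_0$ (resp. $A_1$) be the square matrix with indices $0,\ldots,j$ whose entry $(i-1,i)$ is $1$ when $\varepsilon_i=0$ (resp. $\varepsilon_i=1$), all other entries being $0$. For any series $F$, the coefficient of our word is the entry $(0,j)$ of $F(A_0,A_1)$.

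Formula (\ref{E4}) evaluates $\Phi^{[N]}$ on any pair of strictly upper triangular matrices in polynomially many arithmetic operations, the entries being polynomials in $\alpha,\beta$ truncated at degree $k$. By (\ref{E2}), $k$ such evaluations and one more give the approximation to $W$ on such a pair. Finally, put $Y_0=A_1$, $G_i=W(t_iA_0,t_iY_{i-1})$ and $Y_i=G_i^{-1}Y_{i-1}G_i$. Then
$$\Psi(t)(A_0,A_1)=G_1\cdots G_k\,\Phi(A_0,Y_k).$$
The approximate value of $P_\xi(t)$ lies in $d^{-k}\Z$ and is bounded by $\exp(Ck^2)L^k$. We only divide by integers whose prime factors divide $d$. So the whole computation can be done modulo a sufficiently large integer prime to $d$, of polynomial length. Proposition \ref{P1} follows.

\section{A symbol on the square of an elliptic curve}\label{S3}

In this section and the next, $n\geqslant3$ is odd, $\nu=n-2$, and $p$ is an odd prime.

When $p-1$ divides $2(n-1)$, the group $H^2(\Z[1/p],\F_p(n))$ is zero. Indeed, either $\F_p(n)=\mu_p$, and $\Z[1/p]$ has no $p$-torsion in its Picard and Brauer groups; or the group is dual to a group of unramified characters of $\Q(\sqrt p)$, whose class number is less than $p$. These primes do not contribute to Theorem \ref{T4}. We assume from now on that $p-1$ does not divide $2(n-1)$. Then $p\geqslant7$, and
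\begin{equation}\label{E5}
0,\quad 1,\quad n-1,\quad 1-n,\quad 2-n\qquad\hbox{are distinct modulo }p-1.
\end{equation}

Put $K=\Q(i)$, $\cO=\Z[i]$, $\cO_p=\cO\otimes\Z_p$ and $c=1+i$, and let $\Nm$ denote the norm. For $m$ divisible by $p$, the localization sequence
\begin{equation}\label{E6}
0\to H^2(\cO[1/m],\Z_p(n))\to H^2(\cO[1/mm'],\Z_p(n))\to\bigoplus_{v\mid m',\,v\nmid m}H^1(\F_v,\Z_p(n-1))
\end{equation}
is exact. Identities in $H^2$ may therefore be checked after inverting further primes.

\subsection{Construction}

Let $E$ be the elliptic curve $Y^2=X^3-X$ over $\cO[1/6p]$, with its multiplication by $\cO$. We have $E[c]=\{0,Q\}$ with $Q=(0,0)$. Fix an isomorphism $T_pE\simeq\cO_p$. The Galois group acts on it by a character whose norm is the cyclotomic character. Put $A=E\times E$.

On $E$ and on $A$, let $\cL$ be the projective system of sheaves $[p^r]_*\Z/p^r$, with traces as transition maps (see \cite{Ki}). Its cohomology groups are understood as projective limits of finite groups. We use three properties:
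\begin{itemize}
\item On a geometric fibre of dimension $g$, the cohomology of $\cL$ is $\Z_p(-g)$ in degree $2g$ and zero elsewhere, because $[p]_*$ acts on $H^i$ by $p^{2g-i}$.
\item The stalk of $\cL$ at a torsion point of order prime to $p$ is canonically the ring of $\Z_p$-valued measures on the Tate module.
\item $\cL$ is compatible with products, and with pull-back by isogenies of degree prime to $p$.
\end{itemize}
By the first property and the Gysin sequence, there is a unique class
$$\pol\in H^1(E-E[c],\cL(1))$$
with residue $(0)-(Q)$. The function $X$ has divisor $2(Q)-2(0)$, and is equal to its own norm under any isogeny of odd degree, up to a fourth root of unity. So $\pol$ is the system of Kummer classes of $X^{-1/2}$.

Let $\cC$ be the set of primitive vectors $v=(v_1,v_2)\in\cO^2$ with $v_2$ prime to $3c$, taken up to units. For $v\in\cC$, let $D_v=Ev+A[c]$. This is a disjoint union of two translates of an elliptic curve in $A$.

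Define $\epsilon(P_1,P_2)$ on $A[c]$ to be $1$ if $P_2=0$ and $-1$ otherwise. We view $\epsilon$ as an element of $H^4_{A[c]}(A,\cL(2))=H^0(A[c],\cL)$. Its sum over each component of $D_v$ is zero, since $v_2$ is prime to $c$. The Gysin sequence on these components gives, as for $\pol$, a unique class
$$\eta_v\in H^1(D_v-A[c],\cL(1))=H^3_{D_v-A[c]}(A-A[c],\cL(2))$$
with boundary $\epsilon$.

Let $v,w\in\cC$ and $D=D_v\cup D_w$. The class $\eta_v-\eta_w$ has zero boundary, and $H^3_{A[c]}(A,\cL(2))=0$ by purity. So it comes from a unique element of $H^3_D(A,\cL(2))$. As $H^2$ and $H^3$ of $A$ with coefficients in $\cL(2)$ vanish, that element is the boundary of a unique class
$$\Theta(v,w)\in H^2(A-D,\cL(2)).$$
By uniqueness, $\Theta(u,v)+\Theta(v,w)=\Theta(u,w)$ wherever the three classes are defined.

Let $\cP$ be the $\cO$-module of polynomials in $z_1,z_2,\bar z_1,\bar z_2$ which are homogeneous of degree $\nu$ both in $z$ and in $\bar z$. An element $f\in\cP$ is a function on $T_pA=\cO_p^2$. Integration of $f$ is a Galois equivariant map from measures to $\cO_p(\nu)$. The finite \'etale subscheme $Z=(E[3]-0)\times0$ meets no $D_v$, since $v_2$ is prime to $3$. We can thus define
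$$\varpi(v,w;f)=\tr_Z\int f\;\Theta(v,w)\ \in\ H^2(\cO[1/6p],\cO_p(n)).$$

Let $g\in{\rm M}_2(\cO)$ have lower left entry divisible by $3c$ and determinant prime to $6p$. It acts on $\cC$, viewed as a set of lines, and it preserves $\epsilon$ and $Z$. After inverting $\det g$, the uniqueness statements above give $g_*\eta_v=\eta_{gv}$, and then $g_*\Theta(v,w)=\Theta(gv,gw)$. Consequently
\begin{equation}\label{E7}
\varpi(gv,gw;f)=\tr_{g^{-1}Z}\int(f\circ g)\;\Theta(v,w).
\end{equation}

\subsection{The size of the image}

Let $\Gamma=\Gamma_0(3c)\subset{\rm SL}_2(\cO)$. Let a matrix $g$ act on $\cP$ by $f\mapsto f\circ{\rm adj}(g)$. Let $\Z[\cC]^0$ be the group of divisors of degree $0$ on $\cC$. We put
$$M=(\Z[\cC]^0\otimes\cP)_\Gamma$$
and write $[v,w;f]$ for the class of $((v)-(w))\otimes f$. By (\ref{E7}), $\varpi$ is a homomorphism on $M$. So is $b:[v,w;f]\mapsto f(v)-f(w)$. Let ${\rm Re}\,\varpi$ be the first component of $\varpi$ in the decomposition $\cO_p=\Z_p\oplus\Z_pi$.

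\begin{prop}\label{P2}--- There is an integer $M_n\leqslant\exp(Cn^3)$, independent of $p$, such that the subgroup $\mathcal B=({\rm Re}\,\varpi)(\ker b)$ of $H^2(\cO[1/6p],\Z_p(n))$ has order dividing $M_n$.
\end{prop}

Let $\pi_0=2+i$. The Hecke operator $T$ at $\pi_0$ acts on $M$ as the sum of the six matrices
$$g_j=\begin{pmatrix}1&j\\0&\pi_0\end{pmatrix}\quad(0\leqslant j\leqslant4),\qquad g_5=\begin{pmatrix}\pi_0&0\\0&1\end{pmatrix}.$$
Their kernels are the six lines of $A[\pi_0]$, so that $\sum g_j^{-1}Z=\pi_0^{-1}Z+5Z$ as cycles. We have $f\circ{\rm adj}(g_j)\circ g_j=f\circ\pi_0=5^\nu f$. Applying (\ref{E7}) to the $g_j$ and to the scalar matrix $\pi_0$, we get
$$\varpi\circ T=(1+5^{\nu+1})\,\varpi.$$
Hence $\varpi$ factors through $M'=M/(T-1-5^{\nu+1})M$. Let $M_n$ be the order of the torsion subgroup of $M'$.

The group $\Gamma$ is finitely presented, and acts transitively on $\cC$ with finitely generated stabilizers. So $\Z[\cC]^0$ is a finitely presented $\Z[\Gamma]$-module. Fix a presentation, and express in it the images of the generators under the $g_j$. These data do not depend on $n$. Now $\cP$ has rank $O(n^2)$, and a fixed matrix acts on it with entries at most $C^n$. Thus $M'$ is the cokernel of an integer matrix with $O(n^2)$ rows and columns and entries at most $C^n$. The order of its torsion divides any non-zero minor of maximal size, so Hadamard's inequality gives $M_n\leqslant\exp(Cn^3)$.

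It remains to see that $\ker b$ maps into the torsion of $M'$. Put $\cP^*={\rm Hom}_\cO(\cP,{\bf C})$. There is a $T$-equivariant exact sequence
$${\rm Hom}_\Gamma(\Z[\cC],\cP^*)\to{\rm Hom}_\Gamma(\Z[\cC]^0,\cP^*)\to H^1(\Gamma,\cP^*).$$
We use the description of the last group in \cite{Ha}. Interior classes are represented by square integrable harmonic forms, on which $T$ has norm at most $6\cdot5^{\nu/2}$. On the $H^1$ of the boundary, the eigenvalues of $T$ are sums of two numbers of modulus $5^{(\nu+1)/2}$. So $1+5^{\nu+1}$ is not an eigenvalue of $T$ on $H^1(\Gamma,\cP^*)$.

Every $\cO$-linear map $M'\to{\bf C}$ therefore comes from the first group of the sequence. The elements of $\cP^*$ fixed by the unipotent stabilizer of $v$ are the multiples of $f\mapsto f(v)$. As $\Gamma$ is transitive on $\cC$, our map is a multiple of $b$. This proves Proposition \ref{P2}.

\subsection{Values of the symbol}

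Let $q\in\cO$ be a non-unit, squarefree and prime to $6p$. Let $R=\Z_p[\mu_{p^r}]$ with $r\geqslant1$. Let $\theta$ be a ray class character of $K$ of conductor $q$, with values in $\mu_{p^r}$.

Put $S=E[3q]-E[q]$. Its subscheme $S^\circ$ of points of exact order $3q$ is a torsor under $(\cO/3q)^\times$. By the theory of complex multiplication, $\theta$ becomes trivial on it and corresponds to a character of $(\cO/3q)^\times$. For $j\geqslant1$, let
$$e_j=\int\Nm(z)^{j-1}\,\pol|_S\ \in\ H^1(S,\Z_p(j)).$$
Let $e_{j,\theta}\in H^1(\cO[1/6pq],R(\theta)(j))$ be the trace of $e_j$ from $S^\circ$, taken with coefficients twisted by $\theta$.

\begin{prop}\label{P3}--- The cup product $e_{1,\theta^{-1}}\cup e_{n-1,\theta}$ belongs to $\mathcal B\otimes_{\Z_p}R$.
\end{prop}

Represent each class of $(\cO/3q)^\times$ by an element $a$ prime to $c$. Put $v_a=(q,-a)$ and $w=(0,1)$, and consider the isogeny
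$$\phi(t_1,t_2)=t_1v_a+t_2w.$$
It maps $E\times E[c]$ onto $D_{v_a}$ and $E[c]\times E$ onto $D_w$. It sends the cycle $((0)-(Q))\boxtimes((0)-(Q))$ to $\epsilon$. The two residues of $\pol\boxtimes\pol$ therefore push forward to $\pm\eta_{v_a}$ and $\mp\eta_w$. Hence $\phi_*(\pol\boxtimes\pol)=\pm\Theta(v_a,w)$, with a sign independent of $a$.

Take $f_a=\Nm(az_1+qz_2)^\nu$. Then $f_a\circ\phi=\Nm(q)^\nu\Nm(z_2)^\nu$, and $\phi^{-1}Z=\{(t,at):t\in S\}$. Thus
$$\varpi(v_a,w;f_a)=\pm\Nm(q)^\nu\,\tr_S\big(e_1\cup[a]^*e_{n-1}\big).$$

Multiply this by the value at $a$ of the character attached to $\theta$, and sum over $a$. The components of $S$ other than $S^\circ$ contribute $0$, because $\theta$ has conductor $q$. On $S^\circ$, the weighted sum of the $[a]^*e_{n-1}$ is the restriction of $e_{n-1,\theta}$. By the projection formula, the right hand side becomes a unit times $e_{1,\theta^{-1}}\cup e_{n-1,\theta}$.

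On the left hand side, $b[v_a,w;f_a]=-\Nm(q)^\nu$ does not depend on $a$, and the values of the character add up to $0$. So the sum lies in $\mathcal B\otimes R$, as asserted.

\section{Cup products of elliptic elements}\label{S4}

We keep the notations of Section \ref{S3}. Put $\mathcal K=H^2(\cO[1/p],\Z_p(n))$. We shall show that $\mathcal K\subset\mathcal B$. Since $H^2(\Z[1/p],\Z_p(n))$ is a direct summand of $\mathcal K$, Theorem \ref{T4} will then follow from Proposition \ref{P2}.

For $m$ divisible by $p$ and $j\not\equiv0$ modulo $p-1$, the Euler characteristic formula gives
\begin{equation}\label{E8}
\dim H^1(\cO[1/m],\F_p(j))=1+\dim H^2(\cO[1/m],\F_p(j)).
\end{equation}

\subsection{Divisibility of elliptic elements}

Let $\lambda$ be a uniformizer of $R$. We have $\theta\equiv1+\lambda\chi$ modulo $\lambda^2$, where $\chi$ is a character with values in $\F_p$.

\begin{prop}\label{P4}--- Let $j$ be $1$ or $n-1$, and put $h=\dim H^2(\cO[1/6pq],\F_p(j))$. Assume that $\chi(\Fr_c)\neq0$, and that the kernel of the cup product by $\chi$ on $H^1(\cO[1/6pq],\F_p(j))$ is a line. Then $e_{j,\theta}=\lambda^me'$, where $m\leqslant h+1$ and $e'$ reduces modulo $\lambda$ to a generator of that line.
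\end{prop}

Let $\Lambda$ be the Iwasawa algebra over $R$ of the $\Z_p^2$-extension of $K$. We use the main conjecture for $K$, proved for all primes and all characters by Johnson-Leung and Kings \cite[\S5]{JK}, after Rubin (see also \cite[Theorem 4.1]{BF}). It asserts that, for the complex
$$R\Gamma(\cO[1/6pq],\Lambda\otimes R(\theta)(j)),$$
the group $H^1$ has rank $1$, the group $H^2$ is torsion, and the elliptic zeta element ${\bf z}$ of modulus $3cq$ is a basis of the inverse determinant. (The twist by $j-1$ is a character of finite order times a character of the $\Z_p^2$-extension.)

By (\ref{E8}), the complex is represented by a map $\Lambda^{h+1}\to\Lambda^h$ in degrees $1$ and $2$, which vanishes modulo the maximal ideal. The theorem then says that ${\bf z}$ is a unit times the vector of signed maximal minors of this map.

Specialize along the augmentation $\Lambda\to R$. The matrix becomes $\lambda J$, where $J$ modulo $\lambda$ is the Bockstein map, that is, the cup product by $\pm\chi$. By hypothesis and (\ref{E8}), $J$ is surjective. So $H^1(\cO[1/6pq],R(\theta)(j))$ is free, on an element $e''$ which lifts a generator of the line. The specialization ${\bf z}_0$ of ${\bf z}$ is a unit times $\lambda^he''$.

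We now compare ${\bf z}_0$ with $e_{j,\theta}$. The element ${\bf z}$ is formed from the values at points of exact order $3cqp^l$, $l\geqslant1$, of the norm compatible function ${}_{\mathfrak a}\theta_E$ with divisor $\Nm\mathfrak a\,(0)-E[\mathfrak a]$. One then divides by $\Nm\mathfrak a-\Fr_{\mathfrak a}$, which makes the result independent of $\mathfrak a$ \cite[\S3]{JK}. Comparison of divisors and of norms gives
$$(\Nm\mathfrak a-[\mathfrak a]^*)\,X^{-1/2}=(2-[c]^*)\,{}_{\mathfrak a}\theta_E$$
in additive notation, up to roots of unity of order prime to $p$.

Thus $e_{j,\theta}$ is the same construction with the factor $2-\Fr_c$ left in, and with the Euler factors at $c$ and at the primes above $p$ not inserted. These Euler factors specialize into $R$. The factor $2-\Fr_c$ specializes to an element $\delta=2-u\,\theta(\Fr_c)^{\pm1}$ with $u\in\Z_p^\times$. Hence $\delta\,{\bf z}_0\in R\,e_{j,\theta}$. Since $\theta(\Fr_c)-1$ is a uniformizer, $\delta$ has valuation at most $1$. The proposition follows.

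\subsection{Choice of the conductor}

By (\ref{E5}), the local $H^2$ of $\F_p(n)$ vanishes at the primes above $p$. So Poitou--Tate duality identifies the dual of $\mathcal K/p$ with the group of classes in $H^1(\cO[1/p],\F_p(1-n))$ which are locally trivial above $p$. Let $\tau$ be a non-zero class of this kind. By (\ref{E8}), we can also fix a non-zero $\kappa\in H^1(\cO[1/p],\F_p(n-1))$.

\begin{prop}\label{P5}--- There is an integer $s_0$ with the following property. For every $r\geqslant1$, there are distinct primes $\pi_1,\ldots,\pi_s$ of $\cO$, not dividing $6p$, with $1\leqslant s\leqslant s_0$ and $\Nm\pi_i\equiv1$ modulo $p^r$, and characters $\chi_i$ of order $p$ and conductor $\pi_i$, such that $q=\prod\pi_i$ and $\chi=\sum\chi_i$ satisfy:

$a)$ $\chi(\Fr_v)\neq0$ for every prime $v$ dividing $6p$;

$b)$ the kernel of the cup product by $\chi$ on $H^1(\cO[1/6pq],\F_p(j))$ is spanned by $\pi_1$ for $j=1$, and by $\kappa$ for $j=n-1$;

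$c)$ the pairing with $\tau$ extends to a linear form $\ell$ on $H^2(\cO[1/pq],\F_p(n))$ with $\ell(\pi_1\cup\kappa)\neq0$.
\end{prop}

We take only primes $\pi$ which split completely in $F=K(\mu_{p^r})$, and at which $\kappa$ and $\tau$ are locally trivial. Such a prime has a character of order $p$ and conductor $\pi$. This character vanishes on $\Fr_v$ if and only if a generator of $v$ is a $p$-th power modulo $\pi$.

Restriction to $F$ is injective on $H^1(K,\F_p(j))$ when $j\not\equiv0$ modulo $p-1$. It does not kill a character of order $p$ which is ramified at a prime not above $p$. Classes belonging to different twists in (\ref{E5}) restrict to different eigenspaces. By Chebotarev's theorem, we may therefore prescribe independently the values on $\Fr_\pi$ of the classes that occur below.

\medskip\noindent{\it The first prime.} The group $H^2(\cO[1/p],\F_p)$ vanishes by Poitou--Tate duality, since $\cO$ is principal, has four units, and $\mu_p\not\subset K_v$ for $v\mid p$. Choose cocycles for $\kappa$ and $\tau$, and a cochain $\rho$, unramified outside $p$, with $d\rho=\kappa\cup\tau$.

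For $v\mid p$, write $\tau=d\tau_v$ on the decomposition group. For $v\mid q$, the cocycle $\tau$ vanishes on that group and we put $\tau_v=0$. These data lift $\tau$ to the cohomology with compact supports of $\cO[1/pq]$, and so define the extension $\ell$. The cochains $\rho_v=\rho+\kappa\cup\tau_v$ are local characters. The product of $\kappa$ by the lift of $\tau$ is, up to sign, the image of the family $(\rho_v)$ in $H^2_c$. Therefore
\begin{equation}\label{E9}
\pm\ell(\pi_1\cup\kappa)=\sum_{v\mid pq}{\rm inv}_v(\pi_1\cup\rho_v)=\pm\rho(\Fr_{\pi_1})+\sum_{v\mid p}{\rm inv}_v(\pi_1\cup\rho_v).
\end{equation}
The last sum depends only on the ray class of $\pi_1$ modulo $p^2$.

Choose $g_0\in G_F$ on which $\kappa$ and $\tau$ vanish, and on which the Kummer character of each prime dividing $6p$ does not vanish. By (\ref{E5}), $\kappa$ and $\tau$ are independent on $G_{K(\mu_p)}$. So this group contains $g,g'$ with
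$$\rho([g,g'])=\pm\big(\kappa(g)\tau(g')-\kappa(g')\tau(g)\big)\neq0.$$
Replacing $g_0$ by $g_0[g,g']$ changes the value of $\rho$, and changes nothing in any abelian extension of $K(\mu_p)$. For one of these two choices of $\Fr_{\pi_1}$, the expression (\ref{E9}) is not zero. This gives $c)$, and $a)$ for $\chi_1$.

\medskip\noindent{\it The other primes.} For $i\geqslant2$ we require that $\pi_1,\ldots,\pi_{i-1}$ and the primes dividing $6p$ be $p$-th powers modulo $\pi_i$, and that
$$(\chi_1+\ldots+\chi_{i-1})(\Fr_{\pi_i})\neq0.$$
Adding $\chi_i$ then does not change the restriction of $\chi$ at the earlier primes, nor at those dividing $6p$. In particular $a)$ persists.

Let $\cS_i\subset H^1(K,\F_p(n-1))$ be the Selmer group with the following local conditions: none above $p$; at each of $\pi_1,\ldots,\pi_i$, the line spanned by the restriction of $\chi$; the unramified condition elsewhere. It contains $\kappa$. The lines just mentioned are transverse to the unramified lines. The dual Selmer group $\cS_i^*\subset H^1(K,\F_p(2-n))$ has dimension $\dim\cS_i-1$. This holds for $i=0$ by (\ref{E8}) and duality, and replacing a line by a line does not alter the difference of the dimensions.

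Suppose that $\dim\cS_i>1$. Choose $\kappa'\in\cS_i$ independent of $\kappa$, and $\kappa^*\neq0$ in $\cS_i^*$. Require in addition that $\kappa'$ and $\kappa^*$ do not vanish on $\Fr_{\pi_{i+1}}$. The reciprocity law, applied with $\kappa^*$, shows that each element of $\cS_{i+1}$ is unramified at $\pi_{i+1}$, hence locally trivial there. So $\dim\cS_{i+1}=\dim\cS_i-1$. Since $\dim\cS_1\leqslant\dim\cS_0+1$, we reach $\cS_s=\F_p\kappa$ with $s\leqslant s_0=\dim\cS_0+1$.

\medskip\noindent{\it Proof of $b)$.} Both kernels are non-zero by (\ref{E8}). A class of $H^1(\cO[1/6pq],\F_p(n-1))$ killed by $\chi$ is unramified at $c$ and $3$, by $a)$. At $\pi_i$ it is a multiple of $\chi$, since the local cup product is alternating and non-degenerate. So it lies in $\cS_s=\F_p\kappa$.

A class of $H^1(\cO[1/6pq],\mu_p)$ killed by $\chi$ is represented, by $a)$, by a product $\prod\pi_i^{a_i}$. Let $i$ be the largest index with $a_i\neq0$ in $\F_p$, and suppose that $i\geqslant2$. At $\pi_i$, the earlier primes are $p$-th powers, the later characters are trivial, and $\chi_i\cup\pi_i$ has invariant $0$ by reciprocity. The invariant of the cup product is thus $\pm a_i(\chi_1+\ldots+\chi_{i-1})(\Fr_{\pi_i})$, which is not zero. Hence $i=1$, and Proposition \ref{P5} is proved.

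\subsection{Proof of Theorem 4}

Suppose that $\mathcal K\not\subset\mathcal B$. Then there is a non-zero $\tau$ as above which kills $\mathcal K\cap\mathcal B$. Apply Proposition \ref{P5}. Lift each $\chi_i$ to a character of order $p^r$ and conductor $\pi_i$, and let $\theta$ be the product of these lifts. By Proposition \ref{P4}, applied to $\theta^{-1}$ and to $\theta$,
$$e_{1,\theta^{-1}}\cup e_{n-1,\theta}=\lambda^m\,e'_1\cup e'_{n-1}.$$
Here $e'_1$ and $e'_{n-1}$ reduce to non-zero multiples of $\pi_1$ and $\kappa$. Since $s\leqslant s_0$, the integer $m$ is bounded independently of $r$. We take $r$ so large that $\lambda^m\notin pR$.

By $a)$, Frobenius at $c$ and at $3$ has no invariants on $R(\theta^{\pm1})(j-1)$. So the classes $e'_1$ and $e'_{n-1}$ are unramified at these primes, and our cup product comes from $\cO[1/pq]$. By Proposition \ref{P3} and (\ref{E6}), it lies in $(\mathcal K\cap\mathcal B)\otimes R$. It is therefore killed by the $R/p$-linear extension of $\ell$. But $\ell(e'_1\cup e'_{n-1})$ is a unit of $R/p$, by $c)$, and $\lambda^m\neq0$ in $R/p$. This contradiction proves Theorem \ref{T4}.

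\section{A bound for denominators}\label{S5}

We now prove Theorem \ref{T2}. Let $\mathcal F$ be the group of linear forms on $\cH_n$ if $n$ is even, on $\cA_n$ if $n$ is odd, which are integral on the words of length $n$. It is a saturated subgroup of the group of homogeneous integer polynomials of degree $n$ in $x,y$. Let $N_n\Z$ be its image under the coefficient of $x^{n-1}y$, with $N_n\geqslant1$. We have to bound $N_n$. We do so one prime $p$ at a time, by exhibiting elements of $\mathcal F\otimes\Z_p$.

Let $\Pi$ be the mixed Tate motive of paths on ${\bf P}^1-\{0,1,\infty\}$ between the standard tangential base points at $0$ and $1$, taken modulo the $(n+1)$-st power of the augmentation ideal \cite{DG}. Its graded realization is the space of polynomials of degree at most $n$ in $x,y$.

Let $\Pi'$ be the smallest submotive whose Betti realization contains the straight path. Let $\Pi''$ be the smallest submotive which maps onto $\Q(0)$. By the definition of motivic multiple zeta values as matrix coefficients, the parts of degree $n$ of $\Pi'$ and $\Pi''$ are the duals of $\cH_n$ and $\cA_n$.

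Send the straight path to $1$, and the loops around $0$ and $1$ to $e^x$ and $e^y$. This identifies the $p$-adic realization $\Pi_p$ with the polynomials of degree at most $n$ over $\Q_p$. (The sign of $y$ plays no role in what follows.) The paths span a $G_\Q$-stable lattice, whose elements of pure degree $n$ are the homogeneous polynomials with coefficients in $\Z_p$. An element $g\in G_\Q$ with cyclotomic character $a$ acts by
$$F\mapsto f_g\cdot F(ax,\,af_g^{-1}yf_g).$$
Let $I$ be the ideal generated by $y$. We have $f_g\equiv1$ modulo $I$. So $g$ acts by $a^j$ on the part of degree $j$ of $I/I^2$.

We use the following two results.

$a)$ (Ihara, Deligne; see \cite{Ih}, \cite{De}, \cite{NW}.) Up to sign, the coefficient of $x^{n-1}y$ in $f_g$ is
$$\frac{(a^n-1)B_n}{2\cdot n!}\quad\hbox{if $n$ is even},\qquad\frac{s_n(g)}{(1-p^{n-1})(n-1)!}\quad\hbox{if $n$ is odd and $a=1$}.$$
Here $B_n$ is the Bernoulli number. The Soul\'e character $s_n:G_{\Q(\mu_{p^\infty})}\to\Z_p$ is given modulo $p^r$ by the Kummer character of $\prod_{b\in(\Z/p^r)^\times}(1-\zeta_{p^r}^b)^{b^{n-1}}$.

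$b)$ (A consequence of the Mazur--Wiles theorem; see \cite[\S6]{BK}, \cite{HK}.) For odd $p$ and odd $n\geqslant3$, the class defining $s_n$ has index $|H^2(\Z[1/p],\Z_p(n))|$ in $H^1(\Z[1/p],\Z_p(n))\simeq\Z_p$.

Since $H^1(\Z_p^\times,\F_p(n))=0$, this is also the index of the image of $s_n$ in $\Z_p$. For $p=2$, the product in $a)$ is equal to $2$ modulo fourth powers, and $2$ is not a fourth power in $\Q(\mu_{2^\infty})$. So the image of $s_n$ then has index at most $2$.

Choose $\gamma\in G_\Q$ whose cyclotomic character $a$ is a topological generator of $\Z_p^\times$, or is $5$ if $p=2$. Put
$$\Omega_m=\prod_{0\leqslant j\leqslant n,\ j\neq m}(\gamma-a^j),\qquad\omega_p=\prod_{j=1}^n(1-a^j).$$
The operator $\Omega_m$ preserves the lattice of paths and maps $\Pi_p$ into the $a^m$-eigenspace of $\gamma$. For $m=n$, this eigenspace is the part of degree $n$. For $m=0$ it is a line, contained in $\Pi''_p$ because $\Pi''_p$ maps onto $\Q_p(0)$.

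{\it If $n$ is even}, $\Omega_n1$ lies in $\Pi'_p$, hence in $\mathcal F\otimes\Z_p$. We have $(\gamma-1)1=f_\gamma-1\in I$. Computing modulo $I^2$, we find that the coefficient of $x^{n-1}y$ in $\Omega_n1$ is a unit times $\omega_pB_n/(2\cdot n!)$.

{\it If $n$ is odd} and $g\in G_{\Q(\mu_{p^\infty})}$, then $\Omega_n(g-1)\Omega_01$ lies in $\Pi''_p$, hence in $\mathcal F\otimes\Z_p$. We have $\Omega_01\equiv\omega_p$ modulo $I$, and $g-1$ kills $I/I^2$. So the coefficient of $x^{n-1}y$ is a unit times $\omega_p^2s_n(g)/(n-1)!$.

The number $\omega_p$ is a unit for $p>n+1$. For the other primes we have $v_p(1-a^j)\leqslant2+v_p(j)$. Hence $\prod_pp^{v_p(\omega_p)}\leqslant\exp(Cn^2\log n)$. The numerator of $B_n$ is at most $\exp(Cn\log n)$. The product over $p$ of the indices of the images of the $s_n$ is at most $\exp(Cn^3)$, by Theorem \ref{T4}. Theorem \ref{T2} follows.

\section{Lower bounds for conjugates}\label{S6}

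\begin{prop}\label{P6}--- Let $V$ be a non-zero subspace of $\cH_k$. There are a non-zero linear form $\psi:V\to\Q$, with integer values on $V\cap\cH_{k,\Z}$, a monomial $t^J$, and a real number $\mu\geqslant\exp(-Ck^3)$, such that the coefficient of $t^J$ in $P_\xi$ is $\mu\,\psi(\xi)$ for every $\xi\in V$.
\end{prop}

Let $r\geqslant0$ be the largest integer for which some product $\partial=\partial_{\sigma_{j_r}}\cdots\partial_{\sigma_{j_1}}$ is not zero on $V$. Fix such a product and put $j_0=k-j_1-\ldots-j_r$. By maximality, $\partial V$ lies in $\Q[\zm(2)]$. So $j_0$ is even and
$$\partial\xi=\psi_0(\xi)\,\zm(j_0)\qquad(\xi\in V)$$
for a non-zero linear form $\psi_0$. When $j_0=0$, we read $\zm(j_0)$, $\zeta(j_0)$ and $N_{j_0}$ as $1$.

Every product of more than $r$ generators kills $V$. By fact $c)$ of Section \ref{S2}, replacing each $\sigma_{j_i}$ by any form $\varphi$ on $\cA_{j_i}$ therefore multiplies $\partial\xi$ by the corresponding factors $\varphi(\zm(j_i))$. We use this twice.

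First, take the forms $\varphi_{j_i}$ of Theorem \ref{T2}. Their operators preserve integrality. Applying them, and then $\varphi_{j_0}$, we see that
$$\psi=N_{j_0}N_{j_1}\cdots N_{j_r}\,\psi_0$$
is integral on $V\cap\cH_{k,\Z}$.

Second, take the homogeneous components of $W$. By (\ref{E3}), the coefficient of $t_1^{j_1}\cdots t_r^{j_r}$ in $P_\xi$ is obtained by applying the operators of the components of degrees $j_1,\ldots,j_r$, and then the period map. It is thus equal to
$$2^r\zeta(j_0)\zeta(j_1)\cdots\zeta(j_r)\,\psi_0(\xi).$$
Since $\zeta(j_i)\geqslant1$ and $\sum j_i^3\leqslant k^3$, the proposition follows.

\medskip
We now prove Theorem \ref{T3}. Proposition \ref{P6}, applied to the line spanned by $\xi$, shows that $P_\xi$ has a coefficient of absolute value at least $\exp(-Ck^3)$.

Put $\beta=(k+1)(L+1)^k$. Suppose that a real polynomial in one variable, of degree at most $k$, has a coefficient of absolute value at least $\delta$. By Lagrange interpolation, its absolute value is less than $\delta/\beta$ at no more than $k$ points of $\{1,\ldots,L\}$.

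Substitute the values $t_1,\ldots,t_k$ one after the other. At each step, except with probability at most $k/L$, the largest absolute value of a coefficient is divided by at most $\beta$. Hence $|P_\xi(t)|\geqslant\exp(-Ck^3)\beta^{-k}$ with probability at least $1-k^2/L$. This is the required bound, after enlarging $C$.

\section{An algorithm to find all relations}\label{S7}

Let $\xi_1,\ldots,\xi_s$ be monomials of weight $k$. For $u\in\Q^s$, put $\xi(u)=\sum u_i\xi_i$. Let $\mathcal R\subset\Q^s$ be the kernel of $u\mapsto\xi(u)$, and let $\|\cdot\|$ denote the Euclidean norm.

\begin{prop}\label{P7}--- The space $\mathcal R$ is spanned by integer vectors of norm at most $H_0=s^s\exp(Csk^3)$.
\end{prop}

Let $V'$ be a subspace of $\Q^s$ which strictly contains $\mathcal R$. Apply Proposition \ref{P6} to $\xi(V')$. We get a non-zero linear form on $V'$, which vanishes on $\mathcal R$ and is integral on $V'\cap\Z^s$. By the first assertion of Proposition \ref{P1}, its norm is at most $\sqrt s\exp(Ck^3)$. Passing from $V'\cap\Z^s$ to the kernel of this form multiplies the covolume by at most that norm.

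Starting from $\Q^s$, we reach $\mathcal R$ in at most $s$ steps. So $\mathcal R\cap\Z^s$ has covolume at most $s^{s/2}\exp(Csk^3)$. Its successive minima are all at least $1$, and Minkowski's second theorem gives the result.

\medskip
We can now prove Theorem \ref{T1}. Take integers $H$, $L$, $D$ of polynomial length, with $L$ a power of $2$, such that
$$H\geqslant2^{s+1}sH_0,\qquad L\geqslant2^ek^2(2H+1)^s,\qquad D>(s+1)H\exp(Ck^3)L^{k^2},$$
the last constant being that of Theorem \ref{T3}. The algorithm has three steps.

\begin{enumerate}
\item Draw $t$ uniformly from $\{1,\ldots,L\}^k$.
\item Compute integers $z_i$ with $|z_i-D\,P_{\xi_i}(t)|\leqslant1$, by Proposition \ref{P1}.
\item Compute an LLL-reduced basis \cite{LLL} of the lattice $\{(u,\sum u_iz_i):u\in\Z^s\}$. Return the components $u$ of those basis vectors whose norm is at most $H$.
\end{enumerate}

Each step takes polynomial time. There are at most $(2H+1)^s$ vectors $u\in\Z^s$ with $\|u\|\leqslant H$. So, with probability at least $1-2^{-e}$, the inequality of Theorem \ref{T3} holds for $\xi(u)$ simultaneously for all of them outside $\mathcal R$. Assume that this is the case.

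For such a vector $u\notin\mathcal R$, we have $|\sum u_iz_i|>(s+1)H-sH=H$. Every lattice vector of norm at most $H$ therefore comes from $\mathcal R$.

For $u\in\mathcal R$, we have $P_{\xi(u)}=0$, so the corresponding lattice vector has norm at most $2s\|u\|$. By Proposition \ref{P7} and \cite[(1.12)]{LLL}, the first $\dim\mathcal R$ vectors of the reduced basis have norm at most $2^{(s-1)/2}\cdot2sH_0\leqslant H$. The vectors returned thus span $\mathcal R$. Being part of a basis of $\Z^s$, they form a basis of $\mathcal R\cap\Z^s$. This proves Theorem \ref{T1}.

\medskip
{\it Remark}--- To test one given identity, lattice reduction is not needed. It suffices to take $L\geqslant2k^2$ and to compare an approximation of $P_\xi(t)$ with the bound of Theorem \ref{T3}. A true identity is then always accepted. A false one is rejected with probability at least $1/2$ at each trial.

\medskip
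The algorithm finds the motivic relations. These hold for the real numbers $\zeta(w)$, but that the real numbers satisfy no others remains the period conjecture. We have not made the constant $C$ explicit, and have not implemented the method. We do not know whether the random choice of $t$ can be avoided.

\begin{thebibliography}{99}\small
\bibitem{Ak} P. Akhilesh, Double tails of multiple zeta values, J. Number Theory 170 (2017), 228--249.
\bibitem{APS} A. Alekseev, M. Podkopaeva, P. \v Severa, On rational Drinfeld associators, Selecta Math. 17 (2011).
\bibitem{BK} S. Bloch, K. Kato, $L$-functions and Tamagawa numbers of motives, in The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem{BBV} J. Bl\"umlein, D. Broadhurst, J. Vermaseren, The multiple zeta value data mine, Comput. Phys. Commun. 181 (2010).
\bibitem{BW} A. Bogdanov, H. Wee, More on noncommutative polynomial identity testing, Proc. 20th IEEE Conference on Computational Complexity, 2005.
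\bibitem{Br1} F. Brown, Mixed Tate motives over $\Z$, Ann. of Math. 175 (2012).
\bibitem{Br2} F. Brown, On the decomposition of motivic multiple zeta values, arXiv:1102.1310.
\bibitem{Br3} F. Brown, Single-valued motivic periods and multiple zeta values, Forum Math. Sigma 2 (2014).
\bibitem{BF} A. Burungale, M. Flach, The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication, arXiv:2206.09874.
\bibitem{De} P. Deligne, Le groupe fondamental de la droite projective moins trois points, in Galois groups over $\Q$, Springer, 1989.
\bibitem{DG} P. Deligne, A. Goncharov, Groupes fondamentaux motiviques de Tate mixte, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem{Ha} G. Harder, Eisenstein cohomology of arithmetic groups. The case ${\rm GL}_2$, Invent. Math. 89 (1987).
\bibitem{Hi} M. Hirose, Confluence relations, Hoffman basis over $\Z_{(2)}$, and the Deligne--Drinfeld conjecture, arXiv:2610.23719.
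\bibitem{HK} A. Huber, G. Kings, Bloch--Kato conjecture and Main Conjecture of Iwasawa theory for Dirichlet characters, Duke Math. J. 119 (2003).
\bibitem{Ih} Y. Ihara, Braids, Galois groups, and some arithmetic functions, Proc. ICM Kyoto 1990.
\bibitem{JK} J. Johnson-Leung, G. Kings, On the equivariant main conjecture for imaginary quadratic fields, J. reine angew. Math. 653 (2011); arXiv:0804.2828.
\bibitem{Ki} G. Kings, Eisenstein classes, elliptic Soul\'e elements and the $\ell$-adic elliptic polylogarithm, in The Bloch--Kato conjecture for the Riemann zeta function, Cambridge Univ. Press, 2015.
\bibitem{KZ} M. Kontsevich, D. Zagier, Periods, in Mathematics unlimited -- 2001 and beyond, Springer, 2001.
\bibitem{LM} T. Q. T. Le, J. Murakami, Kontsevich's integral for the Kauffman polynomial, Nagoya Math. J. 142 (1996).
\bibitem{LSSW} E. Lecouturier, R. Sharifi, S.-C. Shih, J. Wang, Eisenstein cocycles for imaginary quadratic fields, arXiv:2504.19125.
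\bibitem{LLL} A. K. Lenstra, H. W. Lenstra, L. Lov\'asz, Factoring polynomials with rational coefficients, Math. Ann. 261 (1982).
\bibitem{MR} B. Mazur, K. Rubin, Kolyvagin systems, Mem. Amer. Math. Soc. 168 (2004).
\bibitem{MS} W. McCallum, R. Sharifi, A cup product in the Galois cohomology of number fields, Duke Math. J. 120 (2003).
\bibitem{NW} H. Nakamura, Z. Wojtkowiak, On explicit formulae for $l$-adic polylogarithms, Proc. Sympos. Pure Math. 70 (2002).
\bibitem{SV} R. Sharifi, A. Venkatesh, Eisenstein cocycles in motivic cohomology, arXiv:2011.07241.
\bibitem{So} C. Soul\'e, Perfect forms and the Vandiver conjecture, J. reine angew. Math. 517 (1999).
\end{thebibliography}
\end{document}
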